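\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\title{Hyperbolicity is not dense between $C^1$ and $C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{proposition}{Proposition}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\maketitle

\begin{abstract}
Hyperbolic interval maps are dense in the $C^k$ topology for every integer
$k\ge 1$. We show that density fails between $C^1$ and $C^2$.
For $0<\alpha\le 1$, the even maps of class $C^{1+\alpha}$ contain a non-empty
open set of unimodal maps, all having the dynamics of the quadratic map at the
limit of period doubling. These maps are structurally stable but not
hyperbolic. They come from an attracting periodic orbit of the doubling
operator. For $\alpha<1$ density also fails, for a different reason, in the
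space of all $C^{1+\alpha}$ maps.
\end{abstract}

\section{Introduction}

A $C^1$ map of a compact interval is \emph{hyperbolic} if the points not
attracted to a hyperbolic attracting cycle form a compact set on which the map
is expanding. All critical points of such a map are attracted to cycles.
Density of hyperbolic maps was proved by Jakobson~\cite{JA} in the $C^1$
topology, by Graczyk and \'Swi\c{a}tek~\cite{GS} and Lyubich~\cite{LY} in the
quadratic family, by Kozlovski~\cite{KO} for smooth unimodal maps, by
Shen~\cite{SH} in the $C^2$ topology, and by Kozlovski, Shen and van
Strien~\cite{KSS} in every $C^k$ topology. In each of these settings, a map with
a recurrent non-periodic critical point cannot be structurally stable.

For $k\ge2$ these proofs combine real distortion estimates with rigidity
theorems from holomorphic dynamics. The real theory goes a long way on its own.
Kozlovski and Sands~\cite{KS} showed that inverse branches near critical values
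have positive Schwarzian derivatives of higher order, so that smooth maps
increasingly resemble holomorphic ones. At the other end of the smoothness
scale, the basic cross-ratio estimates need no more than a Lipschitz
derivative~\cite[chapter~IV]{MS}. If such estimates were the reason why
non-hyperbolic maps are unstable, density should hold wherever they do.

In this paper we show that it does not. The best known non-hyperbolic
behaviour, the limit of a period doubling cascade, can be stable under
perturbation.

Let $I=[-1,1]$. For $0<\alpha\le1$ let $C^{1+\alpha}$ be the Banach space of
functions on $I$ with $\alpha$-H\"older derivative, so that $\alpha=1$ means a
Lipschitz derivative. The \emph{core} of a unimodal map $g$ with its maximum at
$0$ is $[g^2(0),g(0)]$. We call $g$ a \emph{Feigenbaum map} if, on its core, it
is topologically conjugate to the quadratic map at the limit of period doubling,
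restricted to the core of that map. The critical point of a Feigenbaum map is
recurrent and not periodic. Our main result is:

\begin{theorem} \label{tmain}
Let $0<\alpha\le1$. There is an even map $f\in C^{1+\alpha}$ and a $\delta>0$
such that every $g\in C^{1+\alpha}$ with $Dg(0)=0$ and
$\|g-f\|_{C^{1+\alpha}}<\delta$ maps $I$ into itself and is a Feigenbaum map.
\end{theorem}

The condition $Dg(0)=0$ is automatic for even maps. Thus in the space of even
$C^{1+\alpha}$ maps hyperbolicity is not dense, and structural stability (on the
core) does not imply hyperbolicity. Feigenbaum maps need not lie on the boundary
of positive entropy, in contrast with the smooth case~\cite{CT}. There is also an
open set of one-parameter families containing no parameter that is either
regular or stochastic.

The same phenomenon occurs at critical points of any order. Given $\ell>1$, put
$\alpha=\min(1,\ell-1)$ and, for a continuous function $u$,
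\begin{equation} \label{enorm}
\|u\|_\ell=|u(0)|+\sup_{0<t\le1}t^{-\ell}\,
\|u(t\,\cdot)-u(0)\|_{C^{1+\alpha}(I\setminus\frac12 I)}.
\end{equation}

\begin{theorem} \label{torder}
For every $\ell>1$ there is a $C^\infty$ periodic function $\Omega$ and a
unimodal map
$$
f(x)=a-|x|^\ell\,\Omega(\log|x|)
$$
from $I$ into its interior, with $|Df(x)|$ comparable to $|x|^{\ell-1}$, such
that every $g$ with $\|g-f\|_\ell$ sufficiently small is a Feigenbaum map.
\end{theorem}

The conclusion survives $C^2$-small changes of $\Omega$, so $\Omega$ can be taken
to be a trigonometric polynomial. The norm $\|\phi\circ f-f\|_\ell$ is small
whenever $\phi$ is $C^2$ close to the identity, so all these maps $\phi\circ f$
are Feigenbaum maps. In particular, for each $k$ there is a $C^k$ unimodal map
$f$, analytic away from its critical point, for which $f+c$ is a Feigenbaum map
for a whole interval of values of $c$.

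The closest earlier work is that of Chandramouli, Martens, de Melo and
Tresser~\cite{CMMT}. They showed that for maps with Lipschitz derivative the
period doubling fixed point is not unique and renormalisation has infinite
entropy. From them we take the idea of prescribing a map on a geometric sequence
of intervals and interpolating in the gaps. They use affine pieces. With M\"obius
pieces it becomes possible to remove the unstable direction of renormalisation
altogether. For a pure power law $|x|^\ell$ an unstable eigenvalue is always
present~\cite{EE}. Examples of non-monotone bifurcation, such as~\cite{NY,BR},
show that an individual critical relation can unfold in the wrong direction.
Theorem~\ref{tmain} needs a whole infinite cascade to be insensitive to all
perturbations.

When $\alpha<1$, density fails even if no critical point is specified:

\begin{theorem} \label{trough}
Let $0<\alpha<1$. There is a non-empty open subset of $C^{1+\alpha}$, consisting
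of maps of $I$ into itself, which contains no hyperbolic map. A residual set of
its members have infinitely many attracting cycles.
\end{theorem}

The proof of theorem~\ref{trough} transplants Newhouse's thickness
argument~\cite{NE} to dimension one, and the maps involved have infinitely many
critical points. None of these results conflicts with~\cite{KSS}, because smooth
maps are not dense in $C^{1+\alpha}$.

The results have two limitations. First, they say nothing about critical points
that follow an exact power law of non-integer order, for which
see~\cite{GY}. Second, the map we construct does not have negative Schwarzian
derivative, although it is M\"obius near every point of its attractor other than
the critical point. We have not been able to decide whether theorem~\ref{torder}
holds for a map with negative Schwarzian derivative, or with inverse branches
satisfying the higher order conditions of~\cite{KS}.

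\medskip\noindent
\emph{Organisation.}
Section~\ref{sdist} describes a measure of the distance from a diffeomorphism to
the M\"obius group. In section~\ref{smob} we find an orbit of period two for the
doubling operator on M\"obius maps whose derivative is nilpotent.
Section~\ref{sconstr} builds an interval map around this orbit, and
section~\ref{sstable} shows that the renormalisations of nearby maps never leave
a neighbourhood of it. Theorems~\ref{tmain} and~\ref{torder} are deduced in
section~\ref{smain}. Section~\ref{srough}, which is independent of the others,
proves theorem~\ref{trough}.

\section{Cross-ratio distortion} \label{sdist}

In this section we collect two elementary properties of the classical two-point
form of the Schwarzian derivative. Fix $0<\alpha\le1$. For a $C^1$
diffeomorphism $\varphi$ defined on an interval, write
$$
B\varphi(x,y)=\log\frac{D\varphi(x)\,D\varphi(y)\,(x-y)^2}
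{(\varphi(x)-\varphi(y))^2},
\qquad
[\varphi]=\sup_{x\neq y}\frac{|B\varphi(x,y)|}{|x-y|^\alpha}.
$$
Up to a factor $-2$, $B\varphi$ is the logarithm of an entry of the matrix
in~\cite[proposition~2]{KS}. It vanishes identically if $\varphi$ is a M\"obius
transformation.

\begin{lemma}[Composition] \label{lcomp}
We have $[\varphi\circ\psi]\le[\varphi]\,\sup|D\psi|^\alpha+[\psi]$. If
$\log|D\varphi|$ is $\alpha$-H\"older with constant $c$ then $[\varphi]\le 2c$.
\end{lemma}
\begin{proof}
The chain rule gives
$B(\varphi\circ\psi)(x,y)=B\varphi(\psi(x),\psi(y))+B\psi(x,y)$, which implies
the first statement. The second follows by applying the mean value theorem to
the difference quotient.
\end{proof}

\begin{lemma}[M\"obius approximation] \label{lapprox}
There is an absolute constant $K$ with the following property. Let $Y=[0,y_*]$
with $1\le y_*\le2$, and let $\varphi$ be a $C^1$ diffeomorphism on $Y$ with
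$1/2\le|D\varphi|\le2$ and $[\varphi]\le1$. Then some M\"obius transformation $M$
satisfies $\|\varphi-M\|_{C^1(Y)}\le K[\varphi]$.
\end{lemma}
\begin{proof}
Take $M(y)=\varphi(0)+D\varphi(0)\,y/(1+ky)$, with $k$ chosen so that
$M(y_*)=\varphi(y_*)$. Then $1/4\le1+ky_*\le4$, so $DM$ and $D^2M$ are uniformly
bounded on $Y$. The map $h=M^{-1}\circ\varphi$ is a diffeomorphism of $Y$ that
fixes both endpoints. It satisfies $Dh(0)=1$ and $|Bh|\le\epsilon$, where
$\epsilon=2[\varphi]$. By the definition of $Bh(0,y)$,
\begin{equation} \label{eode}
\frac{Dh(y)}{h(y)^2}=\frac{e^{Bh(0,y)}}{y^2}.
\end{equation}
Integrating from $y$ to $y_*$ shows that $1/h(y)-1/y_*$ and $1/y-1/y_*$ agree up
to a factor $e^{\pm\epsilon}$. Hence so do $h(y)$ and $y$, and~(\ref{eode}) gives
$e^{-3\epsilon}\le Dh\le e^{3\epsilon}$. Thus
$\|h-\Id\|_{C^1}$ is at most a constant times $\epsilon$, and the result follows.
\end{proof}

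\section{Doubling of M\"obius maps} \label{smob}

In this section we study the finite-dimensional system behind the example. Let
$\lambda>0$ be small and put $A(x)=-x/\lambda$. A positive number $\tau$ will
also denote the map $y\mapsto\tau y$, and we often omit the symbol $\circ$.

If $f=\phi\circ\omega$ then the doubled map $A f^2A^{-1}$ equals
$\hat\phi\circ\hat\omega$, where
$$
\hat\omega=\tau^{-1}\,\omega\, A^{-1},\qquad
\hat\phi=A\,\phi\,\omega\,\phi\,\tau .
$$
When $\tau$ is small, $\hat\phi$ involves $\omega$ only near the critical value
$\phi(0)$. If $\omega$ is M\"obius there and $\phi$ is M\"obius, then $\hat\phi$
is M\"obius too. We choose the M\"obius pieces of $\omega$ so as to make this
action attracting.

Fix $\ell>1$, and let $\kappa\in[0,\lambda^3]$ be a parameter. Set
$$
\phi_0(y)=1-y,\quad \phi_1(y)=1-\frac{y}{1-\kappa y},\quad
\tau_0=\lambda+\kappa(1+\lambda),\quad \tau_1=\frac{\lambda^{2\ell}}{\tau_0}.
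$$
Indices on these and on the following objects are taken modulo $2$. Define
\begin{equation} \label{eH}
H_i=A^{-1}\phi_{i+1}\,\tau_i^{-1}\phi_i^{-1},\qquad
W_i=\phi_i^{-1}H_i,\qquad
\Phi_i(M)=A\,M\,W_i\,M\,\tau_i .
\end{equation}
Each $\Phi_i$ is a smooth self-map of the real M\"obius group, and
$\Phi_i(\phi_i)=\phi_{i+1}$. So $\phi_0$ is a fixed point of
$\Phi=\Phi_1\circ\Phi_0$.

\begin{lemma}[Nilpotence] \label{lnil}
For every sufficiently small $\lambda$ there is a $\kappa\in(0,\lambda^3)$ for
which the derivative of $\Phi\circ\Phi$ at $\phi_0$ is zero.
\end{lemma}
\begin{proof}
Identify the tangent space at $\phi_i$ with the three-dimensional space of
polynomial vector fields of degree at most $2$, by letting $Z$ correspond to the
curve $\exp(tZ)\circ\phi_i$. Write $G_*$ for push-forward by a M\"obius
transformation $G$. Since
$$
\Phi_i(\exp(tZ)\,\phi_i)=A\exp(tZ)\,H_i\exp(tZ)\,\phi_i\,\tau_i,
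$$
the derivative of $\Phi_i$ at $\phi_i$ is $A_*(1+H_{i*})$. This is the familiar
expression of linearised doubling as a sum of two terms~\cite{CCR,JMS}. Hence
\begin{equation} \label{eder}
D\Phi(\phi_0)=A_*(1+H_{1*})\,A_*(1+H_{0*}).
\end{equation}

Represent $A$ by the matrix $\mathrm{diag}(-1,\lambda)$. Using
$\tau_0-\kappa=\lambda(1+\kappa)$, we get from~(\ref{eH})
$$
AH_0=\begin{pmatrix}1+\kappa&\tau_0-1-\kappa\\ \kappa&\lambda(1+\kappa)\end{pmatrix},
\qquad
AH_1=\begin{pmatrix}1-\kappa\tau_1&\tau_1(1+\kappa)-1\\
-\kappa\tau_1&\tau_1(1+\kappa)\end{pmatrix},
$$
with determinants $\tau_0$ and $\tau_1$. Multiplying the first matrix by
$\mathrm{diag}(-\lambda,1)$ shows that $H_0$ has trace zero. So $H_0$ is an
involution, $H_{0*}$ has eigenvalues $1,-1,-1$, and $1+H_{0*}$ has rank one.
Therefore $D\Phi(\phi_0)$ has rank at most one, and its square vanishes as soon
as its trace $E$ does.

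The trace of $G_*$ is $\chi(G)-1$, where $\chi(G)=(\tr G)^2/\det G$.
Expanding~(\ref{eder}) gives four terms. Put
$$
\beta=\frac{(1-\lambda^2)^2}{\lambda^2},\qquad
\beta'=\frac{(1-\lambda^{2\ell})^2}{\lambda^{2\ell}},\qquad
\epsilon=\frac{\tau_0}{\lambda}-1=\frac{\kappa(1+\lambda)}{\lambda}.
$$
The map $AH_1AH_0$ is conjugate to $(\tau_0\tau_1)^{-1}=\lambda^{-2\ell}$. The
matrices of $A\cdot AH_0$ and $AH_1\cdot A$ have traces
$-(1+\kappa)(1-\lambda^2)$ and $-(1-\lambda^{2\ell})$, and determinants
$-\lambda\tau_0$ and $-\lambda\tau_1$. Thus
\begin{align*}
\chi(AA)&=\beta+4, & \chi(AAH_0)&=-\beta\,\frac{(1+\kappa)^2}{1+\epsilon},\\
\chi(AH_1AH_0)&=\beta'+4, & \chi(AH_1A)&=-\beta'(1+\epsilon),
\end{align*}
and
$$
E=4+\beta\left(1-\frac{(1+\kappa)^2}{1+\epsilon}\right)-\beta'\epsilon
\ \le\ 4-(\beta'-\beta)\,\epsilon .
$$
At $\kappa=0$ we have $E=4$. At $\kappa=\lambda^3$ we have
$\epsilon\ge\lambda^2$, so $E<0$ provided $\beta'-\beta>4\lambda^{-2}$. This holds
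for small $\lambda$ because $\ell>1$. The intermediate value theorem gives the
required $\kappa$.
\end{proof}

\section{Construction of the map} \label{sconstr}

In this section we realise the orbit $\phi_0,\phi_1$ by a unimodal map. Let
$\alpha=\min(1,\ell-1)$, and take $\kappa$ from lemma~\ref{lnil}. As
$\lambda\to0$ we have $\tau_0/\lambda\to1$ and $\tau_1/\lambda\to0$, and
$D\phi_i\to-1$ uniformly on $[0,2]$. Put
$$
y_i=W_i(1)=\phi_i^{-1}(-\lambda),\qquad
q_i=\phi_i(\tau_i\,y_{i+1}),\qquad
G_i(x)=\phi_i\bigl(\tau_i\,W_{i+1}(x/\lambda)\bigr).
$$
Then $y_i>1>q_i$, and both numbers tend to $1$. The map $H_i$ is decreasing from
$[q_i,1]$ onto $[-\lambda,\lambda^2]$, and $G_i$ is decreasing near $\lambda$
with $G_i(\lambda)=q_i$. Moreover
\begin{equation} \label{eslopes}
|DH_i|=(1+o(1))\,\frac{\lambda}{\tau_i}\ \mbox{ on }[q_i,1],
\qquad
|DG_i(\lambda)|=(1+o(1))\,\frac{\tau_i}{\tau_{i+1}} .
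\end{equation}
From now on $\lambda$ is fixed. We take it small enough that
$2(2\lambda)^\alpha\le1/2$, and that all the ratios just said to tend to $1$ are
within $1/100$ of it. We also require $\tau_1<\lambda/2$.

\begin{lemma}[Filling the gap] \label{lgap}
For $i=0,1$ there is a $C^\infty$ map $f_i$ with negative derivative on a
neighbourhood of $[\lambda,1]$, equal to $G_i$ near $\lambda$ and to $H_i$ near
$[q_i,1]$, and there are points $\lambda<u_i<v_i<q_i$, such that
\begin{itemize}
\item[(a)] on $[v_i,1]$ we have $f_i<\lambda$ and $|Df_i|>1/2$;
\item[(b)] on $[u_i,v_i]$ we have $|Df_i|>1$;
\item[(c)] on $[\lambda,u_i]$ we have $f_i>v_i$ and $|D(f_i^2)|>1/2$.
\end{itemize}
\end{lemma}
\begin{proof}
On $[\lambda,q_i]$, start with the affine map taking $\lambda$ to $q_i$ and $q_i$
to $\lambda^2$. Its slope is less than $-1$. We may modify it in an arbitrarily
short interval at either end, keeping the values at the endpoints of that
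interval, so that it acquires a prescribed decreasing germ at the end. If the
germ has slope $-s$, this can be done with $|Df_i|\ge0.9\min(1,s)$ on the short
interval. Indeed, it suffices to change the derivative on a much shorter interval
and then correct its integral with a small bump.

Do this first on an interval $[v_i,q_i]$, with the germ of $H_i$. If the interval
is short enough then (a) holds. Next choose $u_i$ so close to $\lambda$ that the
affine map sends $[\lambda,u_i]$ into a neighbourhood of $q_i$ on which $f_i=H_i$
and $|DH_i|\ge0.9\lambda/\tau_i$. Make the second modification on
$[\lambda,u_i]$, with the germ of $G_i$. By~(\ref{eslopes}), on this interval
$$
|D(f_i^2)|\ge0.9^3\min\left(\frac{\lambda}{\tau_i},\frac{\lambda}{\tau_{i+1}}\right)>\frac12 .
$$
On $[u_i,v_i]$ the map is still affine, which gives (b).
\end{proof}

Put $\omega_i=\phi_i^{-1}\circ f_i$ on $[\lambda,1+\eta]$, where $\eta>0$ is
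small. Extend $\omega_0$ and $\omega_1$ to even functions, vanishing at $0$, by
the rule
\begin{equation} \label{escale}
\omega_i(\lambda x)=\tau_i\,\omega_{i+1}(x).
\end{equation}
By the choice of $G_i$, this rule is consistent near $x=1$. So $\omega_i$ is
$C^\infty$ with positive derivative on $(0,1+\eta]$, and
$\omega_i(\lambda^2x)=\lambda^{2\ell}\omega_i(x)$. It is convenient to work on
$I=[-1-\eta,1+\eta]$ until the end of section~\ref{smain}. A linear change of
coordinate returns us to $[-1,1]$. Extend $f_i$ to $I$ by
$f_i=\phi_i\circ\omega_i$, and set
$$
f=f_0=1-\omega_0 .
$$
This map has the form required in theorem~\ref{torder}, with $\Omega$ of period
$2\log(1/\lambda)$, and it takes $I$ into its interior.

Let $Y_i=[0,\omega_i(1+\eta)+\eta]$. As $\eta\to0$ the interval
$\phi_i(\tau_iY_{i+1})$ tends to $[q_i,1]$, and its right endpoint is always $1$.
We fix $\eta$ so small that this interval lies in the interior of a compact
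interval $Z_i\subset I\setminus\frac12I$ on which $\omega_i=W_i$. Then
$\omega_i(Z_i)$ lies in the interior of $Y_i$.
From~(\ref{eH}) and~(\ref{escale}),
$$
A\,f_i^2A^{-1}=f_{i+1}\quad\mbox{on } I .
$$

\section{Stability of the renormalisations} \label{sstable}

In this section we show that the period-two orbit $f_0,f_1$ traps the
renormalisations of every nearby map. The letter $K$ denotes constants that
depend only on the objects fixed in section~\ref{sconstr}.

\begin{proposition} \label{ptrap}
If $\delta=\|g-f\|_\ell$ is sufficiently small, then $g$ is unimodal and the maps
$g_n=A^n g^{2^n}A^{-n}$ satisfy
$$
\|g_n-f_n\|_{C^1(I)}\le K\delta\quad\mbox{for all } n\ge0 .
$$
\end{proposition}
\begin{proof}
By~(\ref{enorm}), $|Dg(x)-Df(x)|\le K\delta|x|^{\ell-1}$. So $g$ is a unimodal map
of $I$ with its maximum at $0$. Put
$$
\tilde\omega_n(x)=\frac{g(0)-g((-\lambda)^nx)}{\tau_0\tau_1\cdots\tau_{n-1}} .
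$$
The denominator is comparable to $\lambda^{n\ell}$. Hence, uniformly in $n$,
\begin{equation} \label{enoise}
\|\tilde\omega_n-\omega_n\|_{C^1(I)}
+\|\tilde\omega_n-W_n\|_{C^{1+\alpha}(Z_n)}\le K\delta .
\end{equation}
Applying lemma~\ref{lcomp} to $W_n^{-1}\circ\tilde\omega_n$, which is
$C^{1+\alpha}$ close to the identity, gives
$[\tilde\omega_n|_{Z_n}]\le K\delta$.

We define diffeomorphisms $\varphi_n$ on $Y_n$ by $\varphi_0(y)=g(0)-y$ and
$$
\varphi_{n+1}=A\,\varphi_n\,\psi_n,\qquad
\psi_n=\tilde\omega_n\,\varphi_n\,\tau_n .
$$
Write $d_n=\|\varphi_n-\phi_n\|_{C^1(Y_n)}$. There is an $\epsilon_0>0$ such that,
if $d_n\le\epsilon_0$ and $\delta\le\epsilon_0$, then
$\varphi_n(\tau_nY_{n+1})\subset Z_n$ and $\varphi_{n+1}$ is a well-defined
diffeomorphism on $Y_{n+1}$. As long as this holds, induction gives
$g_n=\varphi_n\circ\tilde\omega_n$ on $I$. In view of~(\ref{enoise}), it is enough
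to prove that $d_n\le K\delta$ for all $n$. For small $\delta$ this also shows
that the construction never stops. We treat separately the distance from
$\varphi_n$ to the M\"obius group and its position along that group.

The map $\psi_n$ is $C^1$ close to
$W_n\phi_n\tau_n=\phi_n^{-1}A^{-1}\phi_{n+1}$. So $|D\psi_n|\le2\lambda$ if
$\epsilon_0$ is small. Since also $\tau_n\le2\lambda$, lemma~\ref{lcomp} gives
$$
[\varphi_{n+1}]\le\bigl((2\lambda)^\alpha+\tau_n^\alpha\bigr)[\varphi_n]+K\delta
\le\tfrac12[\varphi_n]+K\delta .
$$
Now $[\varphi_0]=0$, so
\begin{equation} \label{eflat}
[\varphi_n]\le K\delta
\end{equation}
for as long as the construction continues, with $K$ independent of $n$.

If $U$ is $C^2$, then $\|u\circ v-U\circ V\|_{C^1}$ is bounded by a constant
times $\|u-U\|_{C^1}+\|v-V\|_{C^1}$. The constant depends only on the $C^2$ norm
of $U$ and the $C^1$ norms of $v$ and $V$. Together with~(\ref{enoise}), this
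shows that every M\"obius transformation $M$ near $\phi_n$ satisfies
\begin{equation} \label{elip}
\|\varphi_{n+1}-\Phi_n(M)\|_{C^1(Y_{n+1})}
\le K\bigl(\|\varphi_n-M\|_{C^1(Y_n)}+\delta\bigr).
\end{equation}
Taking $M=\phi_n$ gives
\begin{equation} \label{eonestep}
d_{n+1}\le K(d_n+\delta).
\end{equation}

Now let $n$ be a multiple of $4$, and suppose that $d_n$ and $\delta$ are small
enough for~(\ref{eonestep}) to keep $d_{n+1},\ldots,d_{n+4}$ below $\epsilon_0$.
By lemma~\ref{lapprox} and~(\ref{eflat}) there is a M\"obius transformation $M$
with $\|\varphi_n-M\|_{C^1}\le K\delta$. Four applications of~(\ref{elip}) give
$$
\|\varphi_{n+4}-\Phi(\Phi(M))\|_{C^1}\le K\delta .
$$
Near $\phi_0$ the $C^1(Y_0)$ distance is comparable to a Riemannian distance on
the M\"obius group. So lemma~\ref{lnil} gives
$$
\|\Phi(\Phi(M))-\phi_0\|_{C^1}\le K\|M-\phi_0\|_{C^1}^2\le K(d_n+\delta)^2 .
$$
Thus $d_{n+4}\le K_1(d_n^2+\delta)$ for some $K_1\ge1$. Since $d_0\le\delta$,
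induction shows that $d_{4m}\le2K_1\delta$ for all $m$, provided $\delta$ is
small. Inequality~(\ref{eonestep}) bounds the remaining $d_n$.
\end{proof}

\section{Proof of the main theorem} \label{smain}

In this section we prove theorems~\ref{tmain} and~\ref{torder}. Call a point
\emph{precritical} if its orbit contains the critical point. We use the following
standard consequence of kneading theory \cite[section~II.3]{MS} and of
Guckenheimer's theorem~\cite{GU}, which shows that the limiting quadratic map
itself satisfies the hypotheses.

\begin{fact} \label{fknead}
Suppose that a unimodal map is infinitely renormalisable, with every
renormalisation of period two, and that its precritical points are dense in its
core. Then it is a Feigenbaum map.
\end{fact}

Let $g$ be as in proposition~\ref{ptrap}, with $\delta$ small. Fix $n$, let
$i\in\{0,1\}$ be its parity, and write $c_j=g_n^j(0)$. The points $c_1,c_2,c_3,c_4$
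are within $K\delta$ of $1,-\lambda,q_i,\lambda^2$ respectively. Put
$$
U_n=\{x\in I: g_n(x)\ge c_2\},\qquad U_n'=\{x\in I:g_n(x)\ge c_3\}.
$$
These intervals are close to $[-1,1]$ and $[-\lambda,\lambda]$. The right
endpoint of $U_n$ is $c_1$ and the left endpoint of $U_n'$ is $c_2$. We have
$g_n(U_n)=[c_2,c_1]\subset U_n$. The interval $g_n(U_n')=[c_3,c_1]$ is disjoint
from $U_n'$, and its image $[c_2,c_4]$ is contained in $U_n'$. Also
$A(U_n')=U_{n+1}$, because $g_n$ is decreasing on $g_n(A^{-1}I)$. So $g$ is
infinitely renormalisable with all periods equal to two. It remains to show that
precritical points are dense.

\begin{lemma}[Expansion] \label{lexp}
With at most two exceptions, every $x\in U_n$ enters $U_n'$ under iteration of
$g_n$. If $j$ is the first entry time then $|Dg_n^j(x)|>1/2$.
\end{lemma}
\begin{proof}
The inequalities in lemma~\ref{lgap} are strict and $f_i$ is even. So for small
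$\delta$ they hold for $g_n$, with a margin independent of $n$, whenever $|x|$
lies in the stated interval or close to it.

Let $x\in U_n\setminus U_n'$. If $|x|\ge v_i$ then (a) shows that
$g_n(x)\in U_n'$ and $|Dg_n(x)|>1/2$. If $|x|\le u_i$ then (c) and (a) show that
$x$ enters $U_n'$ at time $2$, with $|Dg_n^2(x)|>1/2$. Otherwise $g_n(x)>0$ and
$|Dg_n(x)|>1$. Since $g_n$ is monotone and expanding on $[u_i,v_i]$, at most one
point stays in that interval for ever, and it has at most two preimages. Every
other orbit eventually enters $U_n'$, or falls under one of the first two cases,
and has only gained expansion in the meantime.
\end{proof}

\begin{proof}[Proof of theorem~\ref{torder}]
Each $g_n$ has a zero in $I$. So $0$ is a limit of precritical points of $g$
whose orbits take arbitrarily long to reach $0$. Applying iterates of $g$, we see
that every point of the critical orbit is a limit of precritical points. The
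endpoints of the interval $A^{-n}(U_n)$ are not critical, and $g$ maps them to
the critical orbit. So they too are limits of precritical points.

Suppose that an open interval $J$ in the core contains no precritical point. Then
each $g^k(J)$ is an open interval with the same property. It is therefore either
contained in $A^{-n}(U_n)$ or disjoint from it, for every $n$.

We claim that for each $n$ there is a $k$ for which $J_n=A^n(g^k(J))$ lies in
$U_n$ and has length at least $(2\lambda)^{-n}|J|$. This is clear for $n=0$. Given
$J_n$, lemma~\ref{lexp} shows that some point of it enters $U_n'$. By the previous
paragraph all points of $J_n$ then have the same first entry time $j$. So
$J_{n+1}=A(g_n^j(J_n))$ lies in $U_{n+1}$ and has length at least
$|J_n|/(2\lambda)$. This proves the claim, which is absurd for large $n$ because
$2\lambda<1$. Hence precritical points are dense in the core, and
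fact~\ref{fknead} applies.
\end{proof}

\begin{proof}[Proof of theorem~\ref{tmain}]
Apply theorem~\ref{torder} with $\ell=1+\alpha$. The bounds
$|Df(x)|\le K|x|^{\alpha}$ and $|D^2f(x)|\le K|x|^{\alpha-1}$ show that
$f\in C^{1+\alpha}$. Suppose $u\in C^{1+\alpha}$ and $Du(0)=0$. Then the
derivative of $x\mapsto t^{-\ell}u(tx)$ vanishes at $0$, and its H\"older constant
is at most that of $Du$. Hence $\|u\|_\ell\le K\|u\|_{C^{1+\alpha}}$. Take
$u=g-f$.
\end{proof}

\section{Rough critical sets} \label{srough}

In this section we prove theorem~\ref{trough}. Recall the definition of the
\emph{thickness} of a Cantor set in $\R$. From an endpoint of a bounded gap, move
away from the gap until reaching another gap, possibly unbounded, that is at
least as long. Divide the distance travelled by the length of the first gap. The
thickness is the infimum of these ratios. We use two results that can be found
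in~\cite[chapter~4]{PT}, the first due to Newhouse~\cite{NE}.

\begin{fact} \label{fgap}
If the product of the thicknesses of two Cantor sets exceeds $1$, and neither
lies in a complementary interval of the other, then they intersect.
\end{fact}

\begin{fact} \label{fthick}
A Cantor set defined by finitely many expanding $C^{1+\alpha}$ branches persists
under $C^{1+\alpha}$-small perturbation of the branches. The set and its
thickness vary continuously.
\end{fact}

Let $0<\alpha<1$, choose $b$ with $b^{1-\alpha}\ge10^4$, and put
$\rho=b^{-(1+\alpha)}$. The function
$$
w(x)=\sum_{n\ge1}\rho^n\sin(b^nx)
$$
is of class $C^{1+\alpha}$, since its derivative is a Weierstrass function.

\begin{lemma}[Thick critical values] \label{lthick}
If $\|p\|_{C^{1+\alpha}[-1,1]}$ is sufficiently small, then the set of critical
values of $w+p$ on $[-1,1]$ contains a Cantor set $V\subset[-2\rho,2\rho]$ of
diameter at least $\rho$ and thickness at least $\rho/2$.
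\end{lemma}
\begin{proof}
Let $h_n(x)=p(x)+\sum_{m=1}^n\rho^m\sin(b^mx)$ and $r_n=b^{-(n+1)}$. Call $x$
\emph{$n$-good} if $|Dh_n|\le r_n^\alpha/100$ on $[x-5r_n,x+5r_n]$. For small $p$
the point $0$ is $0$-good. Any zero $x\in[-1/2,1/2]$ of $Dh_n$ is $n$-good,
because on this interval
$$
|Dh_n|\le\|p\|_{C^{1+\alpha}}(5r_n)^\alpha+5r_n\sum_{m=1}^nb^{m(1-\alpha)}
\le\left(5\|p\|_{C^{1+\alpha}}+\frac5{b^{1-\alpha}-1}\right)r_n^\alpha .
$$

Let $x$ be $n$-good. Within distance $\pi r_n$ of $x$ there is a point where
$\sin(y/r_n)=1$ and a point where $\sin(y/r_n)=-1$. The function
$Dh_{n+1}(y)=r_n^\alpha\cos(y/r_n)+Dh_n(y)$ changes sign within distance $r_n/50$
of each of them. This gives two zeros $x_+$ and $x_-$ of $Dh_{n+1}$, with
$|x_\pm-x|\le4r_n$. Since $r_n^{1+\alpha}=\rho^{n+1}$,
$$
0.9\,\rho^{n+1}\le\pm\bigl(h_{n+1}(x_\pm)-h_n(x)\bigr)\le1.1\,\rho^{n+1}.
$$

Start from $x=0$ and repeat. All the points obtained lie in $[-1/2,1/2]$. Each
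infinite sequence of signs $(\sigma_n)$ determines a convergent sequence of
points. Its limit is a critical point of $w+p$, because $h_n\to w+p$ in $C^1$. The
corresponding critical value is
$$
p(0)+\sum_{n\ge1}\sigma_n\theta_n\rho^n,
$$
where $\theta_n\in[0.9,1.1]$ depends only on $\sigma_1,\ldots,\sigma_n$. Let $V$ be
the set of these values, and recall that $\rho\le10^{-4}$. The part of $V$ with the
first $n$ signs prescribed has diameter between $1.7\rho^{n+1}$ and
$2.3\rho^{n+1}$. The same bounds hold for the gap between its two halves. The
lemma follows.
\end{proof}

\begin{proof}[Proof of theorem~\ref{trough}]
After an affine change of coordinate we may work on $[-1,2]$. Let
$\gamma=\rho/10$. Choose a $C^{1+\alpha}$ map $f$ of this interval into its
interior as follows. It is affine on neighbourhoods of $[0,(1-\gamma)/2]$ and
$[(1+\gamma)/2,1]$, and maps each of these two intervals onto $[0,1]$. On
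$J=[\frac12-\frac\gamma4,\frac12+\frac\gamma4]$ it is given by
$$
f(x)=\frac12+\frac1{8\rho}\,w\left(\frac{4x-2}{\gamma}\right).
$$
The two affine branches define a Cantor set of thickness $(1-\gamma)/(2\gamma)$.

Let $\mathcal N$ be a small open neighbourhood of $f$ in $C^{1+\alpha}$, and take
$g\in\mathcal N$. By fact~\ref{fthick}, $g$ has an invariant expanding Cantor set
$\Lambda_g$ of thickness greater than $2/\rho$. Its convex hull is close to
$[0,1]$ and its bounded gaps are shorter than $1/8$. By lemma~\ref{lthick} the
critical values of $g|_J$ contain a Cantor set in $[1/4,3/4]$, of diameter at
least $1/8$ and thickness at least $\rho/2$. Fact~\ref{fgap} now gives a critical
point $c\in J$ with $g(c)\in\Lambda_g$. This point is not attracted to a
hyperbolic attracting cycle, so $g$ is not hyperbolic.

Let $\mathcal N_n$ be the set of maps in $\mathcal N$ that have a hyperbolic
attracting cycle of period greater than $n$. This set is open, and we show that it
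is dense in $\mathcal N$. Take $g$ and $c$ as above. The iterated preimages of $c$
under the two expanding branches accumulate at every point of $\Lambda_g$. So
there is such a preimage $y$, of order at least $n$, arbitrarily close to $g(c)$.
Let $\xi$ be a fixed smooth function that equals $1$ on $J$ and vanishes near the
domains of the two branches. For the map $g+(y-g(c))\xi$ the point $c$ is critical
and periodic, with period greater than $n$. This proves density. By Baire's theorem
$\bigcap_n\mathcal N_n$ is residual in $\mathcal N$, and each of its members has
infinitely many attracting cycles.
\end{proof}

\end{document}
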